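\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\Or{{\mathcal O}}
\def\E{{\mathcal E}}
\def\U{{\mathcal U}}
\def\TV{{\rm TV}\,}
\def\tr{{\rm tr}\,}
\def\eps{\epsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\theoremstyle{remark}
\newtheorem{preremark}{Remark}
\newtheorem{preex}{Example}
\newenvironment{remark}{\begin{preremark}}{\qed\end{preremark}}
\newenvironment{ex}{\begin{preex}}{\qed\end{preex}}
\numberwithin{equation}{section}

\begin{document}

\title[Failure of Glimm's theorem]
{Failure of Glimm's theorem for conservation laws with a convex entropy
and multiple characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that strict hyperbolicity cannot be replaced by the existence of a
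strictly convex entropy in Glimm's theorem. Under a non-commutation condition
at a multiple eigenvalue, there are initial data of arbitrarily small total
variation for which no entropy solution keeps a bounded variation, even for a
short time. This applies to plane waves in isotropic elasticity and in ideal
magnetohydrodynamics. For one system of four equations we also find data of
small variation that admit no bounded solution.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The general existence theory for systems of conservation laws in one space
variable,
\begin{equation}\label{cl}
\partial_tu+\partial_xf(u)=0,\qquad u(0,x)=u_0(x)\in\R^d,
\end{equation}
rests on a single a priori estimate. If $f'$ has real and distinct eigenvalues
at a state $u_*$, and $u_0$ is close to $u_*$ and has small total variation,
then \eqref{cl} has a global admissible solution with
\begin{equation}\label{glimm}
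\TV u(t)\le C\,\TV u_0 .
\end{equation}
Glimm \cite{Gl} proved this for genuinely nonlinear or linearly degenerate
fields, and Bianchini and Bressan \cite{BB} removed every assumption except
strict hyperbolicity.

Many systems from continuum physics are not strictly hyperbolic. In an
undeformed isotropic solid the two shear waves have the same speed, and in
magnetohydrodynamics the Alfv\'en speed meets a magnetoacoustic speed where the
transverse magnetic field vanishes. These systems do have a strictly convex
entropy. They are therefore symmetrizable, and one may ask whether this
structure is enough for Glimm's theorem.

Earlier results concern special classes. For the resonant system studied by
Temple \cite{Te} the variation of the conserved quantities cannot be controlled,
but there $f'$ has a Jordan block, which a strictly convex entropy excludes.
On the other hand, bounded variation does propagate for the symmetric model
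$\partial_tu+\partial_x(|u|^2u)=0$, which is of the type introduced by Keyfitz
and Kranzer \cite{KK}; see \cite{LW, Fr}. This is the standard model for weak
transverse waves travelling in one direction in a solid or a plasma \cite{BH}.
For a class of $2\times2$ systems with an umbilic point, Chen and Kan \cite{CK}
obtained bounded solutions by compensated compactness. The examples of growth
of the variation due to Joly, M\'etivier and Rauch \cite{JMR} and to Jenssen
\cite{Je} are strictly hyperbolic, so the initial variation cannot be small
there. As far as we know, the question has remained open for symmetrizable
systems, and in particular for elasticity.

In several space variables the obstruction to \eqref{glimm} is well understood.
Using a theorem of Brenner \cite{Br}, Rauch \cite{Ra} showed that the estimate
forces the Jacobians of the fluxes to commute. With one space variable there is
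only one Jacobian. We shall see that a commutator obstruction nevertheless
appears as soon as it has a multiple eigenvalue. Let $E$ be the eigenspace of
such an eigenvalue of $f'(u_*)$, let $\Pi$ be the spectral projection, and put
\begin{equation}\label{Mr}
M(r)=\Pi f''(u_*)(r,\cdot)|_E,\qquad r\in\R^d .
\end{equation}
Suppose that there is a strictly convex entropy and that
\begin{equation}\label{comm}
[M(r_0),M(r_1)]\ne0
\end{equation}
for some $r_0\in\R^d$ and some eigenvector $r_1$ belonging to another
eigenvalue. We prove that there are then smooth solutions on $[0,1]\times\R$,
uniformly close to $u_*$, with $\TV u(0)$ arbitrarily small and
$\TV u(t)=\infty$ for $0<t\le1$. There are also data of arbitrarily small
variation, equal to $u_*$ outside a compact set, that have no entropy solution
in $L^\infty(0,T;BV)$ for any $T>0$. So the answer to the question is negative.

Rotational symmetry makes the commutator \eqref{comm} vanish in elasticity and
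magnetohydrodynamics, but a condition of higher order leads to the same
conclusions. For an isotropic solid with analytic stored energy the result is
sharp: the above smooth solutions exist near the undeformed state unless the
two shear speeds agree identically, and in that case small smooth solutions
satisfy \eqref{glimm}.

The mechanism is birefringence. A weak wave of another family separates the
multiple eigenvalue slightly, so a short pulse that crosses it splits into
orthogonally polarized pieces. This preserves the $L^2$ norm and increases the
$L^1$ norm. Repeated crossings with different axes give exponential growth, as
in the construction of the Rudin--Shapiro polynomials \cite{Ru}. (Branching at
multiple characteristics is familiar in the linear theory, see Ralston
\cite{Ral}.) By making the pulses short we can take the waves that split them
as weak as we like, and one set of such waves can act on very many pulses.

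The paper is organized as follows.

In Section \ref{unstable} we define unstable states in terms of smooth
solutions, and deduce the non-existence statements from this property.

Section \ref{products} contains the linear estimate for ordered products of
non-commuting translation groups.

In Section \ref{short} we transfer such estimates to \eqref{cl} by weakly
nonlinear geometric optics, and in Section \ref{first} we conclude that
\eqref{comm} implies instability.

In Section \ref{higher} we treat eigenvalues that split to higher order, in
particular for systems with rotational symmetry.

Section \ref{examples} gives the applications to elasticity and
magnetohydrodynamics.

In Section \ref{unbounded} we show by an example that even the amplitude need
not be controlled by the initial variation.

\section{Unstable states}\label{unstable}

Let $\Omega\subset\R^d$ be open and convex, $f\in C^\infty(\Omega;\R^d)$ and
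$A=f'$. We always assume that there is $\eta\in C^\infty(\Omega)$ with
\begin{equation}\label{sym}
\eta''(u)>0,\qquad \eta''(u)A(u)\ \text{symmetric}.
\end{equation}
Then $\eta'A=q'$ for some function $q$. An entropy solution of \eqref{cl} on
$[0,T[\,\times\R$ is a weak solution with values in a compact subset of
$\Omega$ such that
$$
\iint\big(\eta(u)\partial_t\psi+q(u)\partial_x\psi\big)\,dx\,dt
+\int\eta(u_0)\psi(0,x)\,dx\ge0
$$
for $0\le\psi\in C_0^\infty([0,T[\,\times\R)$.

We use the uniqueness theorem of Dafermos and DiPerna in the following form,
see \cite[Chapter 5]{Da}. For every compact $K\subset\Omega$ there is $s>0$ such
that an entropy solution and a Lipschitz solution with values in $K$, whose data
agree on $[a,b]$, agree almost everywhere in $a+st<x<b-st$.

We also use the classical theory of quasilinear symmetrizable systems
\cite[Chapter 2]{Ma}. Smooth data give a unique local smooth solution, with
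finite speed of propagation. It can be continued as long as it stays in a
compact subset of $\Omega$ and its gradient stays bounded. If $0\in\Omega$,
$w_0\in C_0^\infty$ and $T$ are fixed, the solution $u$ with data $aw_0$ exists
on $[0,T]$ for small $a$, and $u/a$ converges in $C^\infty$ to the solution of
the linearized problem when $a\to0$.

\begin{df}\label{dfun}
A state $u_*\in\Omega$ is \emph{unstable} if for every $\eps\in\,]0,1[$ there
is a smooth solution $u$ of \eqref{cl} on $[0,1]\times\R$, equal to $u_*$
outside a compact set, such that
\begin{equation}\label{infl}
|u-u_*|\le\eps,\qquad \TV u(0)\le\eps,\qquad
\TV u(t)\ge1/\eps\quad\text{for }\eps\le t\le1 .
\end{equation}
\end{df}

This does not depend on the choice of norm in $\R^d$. Translations and
dilations in $(t,x)$ map solutions to solutions and preserve the variation.
When $u_*=0$, a sum of smooth solutions with disjoint supports is again a
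solution.

\begin{thm}\label{nonex}
Let $u_*$ be unstable and let $\eps>0$.

{\rm(a)} There is a smooth solution $u$ on $[0,1]\times\R$ with
$|u-u_*|\le\eps$, $\TV u(0)\le\eps$ and $\TV u(t)=\infty$ for $0<t\le1$.
Every entropy solution with the same data agrees with $u$ where both are
defined.

{\rm(b)} There is an absolutely continuous function $u_0$, equal to $u_*$
outside $[0,1]$ and with $\TV u_0\le\eps$, such that no entropy solution with
data $u_0$ belongs to $L^\infty(0,T;BV(]0,1[))$, for any $T>0$.
\end{thm}

\begin{proof}
We may assume that $u_*=0$ and that $\eps$ is small. Let $u_k$, $k\ge1$,
satisfy \eqref{infl} with $2^{-k}\eps$ in place of $\eps$, and let its support
be contained in $|x|<R_k$.

For (a) we take $u=\sum u_k(t,x-x_k)$, where $x_k\to\infty$ so fast that the
supports are disjoint and tend to infinity. Uniqueness follows by comparing
with the partial sums, which are Lipschitz solutions.

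For (b), choose $t_k>0$ with $t_k(R_k+k)\le2^{-k-2}$ and put
$$
\tilde u_k(t,x)=u_k\big(t/t_k,(x-2^{-k})/t_k\big),\qquad
u_0=\sum_k\tilde u_k(0,\cdot).
$$
The intervals $|x-2^{-k}|\le2^{-k-2}$ are disjoint, and $u_0=\tilde u_k(0)$ on
the $k$th of them. Let $u$ be an entropy solution with data $u_0$ on $[0,T[$.
The uniqueness theorem applies to $u$ and $\tilde u_k$ with a constant $s$
independent of $k$. When $k\ge s$ and $t_k<T$ it gives $u=\tilde u_k$ for
$0<t<t_k$, $|x-2^{-k}|<t_kR_k$. Hence the variation of $u(t)$ on $]0,1[$ is at
least $2^k/\eps$ for almost all $t\in[t_k/2,t_k]$.
\end{proof}

\begin{remark}
It follows that no approximation method whose limits are entropy solutions can
satisfy a uniform bound on the variation for these data. In particular this
holds for vanishing viscosity.
\end{remark}

\begin{lma}\label{closed}
The set of unstable states is closed in $\Omega$.
\end{lma}

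\begin{proof}
Suppose that $0$ is a limit of unstable states, and fix $\eps$. Let
$\zeta\in C_0^\infty(\R)$ be equal to $1$ near $0$. Choose an unstable state $a$
with $|a|\le\eps/2$, so small that $\TV(\zeta a)\le\eps/2$ and that the
solution $u_1$ with data $\zeta a$ exists on $[0,1]$ and satisfies
$|u_1|\le\eps$. Then $u_1=a$ near $(0,0)$. Let $u_2$ be given by
Definition~\ref{dfun} for $a$ and $\eps/2$. For large $\ell$ the function
$u_1(t/\ell,x/\ell)+u_2(t,x)-a$ is a solution, and it satisfies \eqref{infl}
with $u_*=0$.
\end{proof}

\section{Products of non-commuting translations}\label{products}

Let $E$ be a Euclidean space of finite dimension and let $\T=\R/L\Z$. If $B$ is
a symmetric operator on $E$ with spectral projections $P_\beta$, the solution
operator of $\partial_tv+B\partial_\theta v=0$ on $\T$ is
\begin{equation}\label{transl}
e^{-tB\partial_\theta}v(\theta)=\sum_\beta P_\beta v(\theta-t\beta).
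\end{equation}
It is isometric on $L^2(\T;E)$, and its norm on $L^1(\T;E)$ is at most
$\dim E$, for all real $t$. Products of such operators behave differently.

\begin{lma}\label{RS}
Let $B'$, $B''$ be symmetric operators on $E$ that do not commute. Put $B_j=B'$
for odd $j$ and $B_j=B''$ for even $j$. For every $\Lambda$ there are $J$,
positive numbers $\tau_1,\dots,\tau_J$, a period $L$ and
$v\in C^\infty(\T;E)$ such that
$$
\|\partial_\theta\U v\|_{L^1}>\Lambda\|\partial_\theta v\|_{L^1},\qquad
\U=e^{-\tau_JB_J\partial_\theta}\cdots e^{-\tau_1B_1\partial_\theta}.
$$
\end{lma}

\begin{proof}
The orthogonal complement of the span of all common eigenvectors is non-zero and
invariant under $B'$ and $B''$. Restricting to it, we may assume that there is
no common eigenvector. Then there is $c\in\,]0,1[$ such that $\|P'P''\|\le c$
whenever $P'$, $P''$ are the projections onto an eigenspace of $B'$ and an
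eigenspace of $B''$.

Fix a unit vector $e$. Let $\omega=(\beta_1,\dots,\beta_J)$ run through the
sequences where $\beta_j$ is an eigenvalue of $B_j$, and let
$e_\omega=P_J\cdots P_1e$, where $P_j$ is the corresponding spectral projection.
By repeated use of Pythagoras' theorem $\sum|e_\omega|^2=1$, while
$|e_\omega|\le c^{J-1}$. Thus
$$
\sum_\omega|e_\omega|\ge c^{1-J}>\Lambda
$$
if $J$ is large. Choose $(\tau_j)$ outside finitely many hyperplanes, so that
the numbers $s_\omega=\sum\tau_j\beta_j$ are distinct, and $L$ so that they are
distinct modulo $L$. For a scalar function $\rho$, \eqref{transl} gives
$$
\U(\rho e)(\theta)=\sum_\omega\rho(\theta-s_\omega)e_\omega .
$$
If $0\ne\rho\in C^\infty(\T)$ has small support, the terms have disjoint
supports, and we can take $v=\rho e$.
\end{proof}

\section{Short waves on a weak background}\label{short}

In this section $u_*=0$, and we fix an eigenvalue $\lambda_0$ of $A(0)$ with
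eigenspace $E$ of dimension $m\ge2$. After replacing $x$ by $x-\lambda_0t$ we
have $\lambda_0=0$. We give $\R^d$ the scalar product $\eta''(0)$. For small
$u$, let $\Pi(u)$ be the spectral projection of $A(u)$ for the group of
eigenvalues near $0$, and put
$$
\lambda(u)=\frac1m\tr\big(A(u)\Pi(u)\big),\qquad
N(u)=\big(A(u)-\lambda(u)\big)\Pi(u).
$$
These are smooth functions. The operators $\Pi(u)$ and $N(u)$ are symmetric
with respect to $\eta''(u)$, and $N(0)=0$.

\begin{df}
A \emph{background} on $[0,T]$ is a family $\bar u=\bar u_h$, $0<h\le h_0$, of
smooth solutions of \eqref{cl} on $[0,T]\times\R$, supported in a fixed compact
set, such that
$$
\bar u_h\to0,\qquad B_h:=h^{-1}N(\bar u_h)\to B\qquad\text{in }C^\infty
\text{ when }h\to0 .
$$
\end{df}

We call $B$ the splitting of the background, and regard $B(t,x)$ as a symmetric
operator on $E$. Notice that $\bar u_h$ may be much larger than $h$. Waves of
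length $h$ polarized along $E$ will be governed by the equation
\begin{equation}\label{lim}
\partial_tv+B(t,x)\partial_\theta v=0,
\end{equation}
where $x$ is a parameter. The proof follows the usual scheme of weakly nonlinear
geometric optics, cf.\ Gu\`es \cite{Gu}. We give the details since the
multiplicity is not constant here.

\begin{prop}\label{wkb}
Let a background on $[0,T]$ with splitting $B$ be given. Let
$v\in C^\infty([0,T]\times\R\times\T;E)$ be a solution of \eqref{lim} with
compact support and mean value zero in $\theta$. For small $\delta>0$ and $h>0$
there are smooth compactly supported solutions $u=u_{\delta,h}$ of \eqref{cl} on
$[0,T]\times\R$, which tend to $0$ uniformly when $h\to0$, such that
$$
\limsup_{h\to0}\ \sup_{0\le t\le T}\Big|\TV u(t)-
\frac\delta L\iint|\partial_\theta v(t,x,\theta)|\,d\theta\,dx\Big|\le C\delta^2 .
$$
\end{prop}

\begin{proof}
A bar indicates evaluation at $\bar u$. For functions of $(t,x,\theta)$, the
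symbols $\Or(\cdot)$ and $o(1)$ will refer to all derivatives. Define the phase
by
$$
\partial_t\varphi+\bar\lambda\partial_x\varphi=0,\qquad\varphi(0,x)=x .
$$
Then $\varphi-x\to0$ in $C^\infty$. We look for an approximate solution
\begin{equation}\label{ansatz}
u^a(t,x)=\bar u+(hV+h^2W)(t,x,\varphi/h),\qquad V=\bar\Pi z,
\end{equation}
where $z(t,x,\theta)$ takes values in $E$. Since $\bar AV=\bar\lambda V+hB_hV$,
Taylor's formula gives
$$
f(\bar u+hV+h^2W)=f(\bar u)+h\bar\lambda V
+h^2\big(B_hV+\bar AW+\tfrac12\bar f''(V,V)\big)+\Or(h^3),
$$
provided that $V,W=\Or(1)$. Hence $\partial_tu^a+\partial_xf(u^a)$ is the value
at $\theta=\varphi/h$ of
\begin{equation}\label{resid}
h\big(\E(V)+\varphi_x(\bar A-\bar\lambda)\partial_\theta W\big)+\Or(h^2),
\end{equation}
where
$$
\E(V)=\partial_tV+\partial_x(\bar\lambda V)
+\varphi_x\partial_\theta\big(B_hV+\tfrac12\bar f''(V,V)\big).
$$

\smallskip
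We first choose $z$. For $X,Y,Z\in E$ put
\begin{align*}
g(X,Y)&=\bar\eta''(\bar\Pi X,\bar\Pi Y),\\
b(X,Y)&=\bar\eta''(B_h\bar\Pi X,\bar\Pi Y),\\
e(X,Y)&=\bar\eta''\big((\partial_t\bar\Pi+\partial_x(\bar\lambda\bar\Pi))X,
\bar\Pi Y\big),\\
c_0(X,Y,Z)&=\bar\eta''\big(\bar f''(\bar\Pi X,\bar\Pi Y),\bar\Pi Z\big).
\end{align*}
The forms $g$ and $b$ are symmetric. When $h\to0$ they tend to
$\langle X,Y\rangle$ and $\langle BX,Y\rangle$, and $e$ tends to $0$.
Differentiating the symmetry relation in \eqref{sym} we get, for all vectors
$X,Y,Z$ in $\R^d$,
$$
\eta'''(X,AY,Z)+\eta''(f''(X,Y),Z)=\eta'''(X,Y,AZ)+\eta''(f''(X,Z),Y).
$$
On the range of $\bar\Pi$ we have $\bar A=\bar\lambda+hB_h$, so this shows that
$c_0(X,Y,Z)-c_0(X,Z,Y)=\Or(h)$. Also $c_0$ is symmetric in $X,Y$. Thus $c_0$
differs by $\Or(h)$ from its complete symmetrization $c$. Let $z$ solve
\begin{equation}\label{profile}
g(\partial_tz+\bar\lambda\partial_xz,\cdot)+e(z,\cdot)
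+\varphi_x\partial_\theta\big(b(z,\cdot)+\tfrac12c(z,z,\cdot)\big)=0,
\qquad z(0)=\delta v(0).
\end{equation}
This is a quasilinear symmetric hyperbolic system in $(t,x,\theta)$ which has
the solution $0$, and its coefficients are bounded in $C^\infty$ uniformly in
$h$. By the standard energy estimates there is $\delta_0>0$, independent of $h$,
such that for $\delta\le\delta_0$ the solution exists on $[0,T]$ and
$z=\Or(\delta)$. Its support lies in a fixed compact set. Its mean value in
$\theta$ solves a homogeneous linear transport equation, and therefore vanishes.

Moreover, \eqref{profile} gives
$\partial_tz+B\partial_\theta z=\Or(\delta^2)+o(1)$. The evolution
\eqref{lim} is isometric on $L^2$ and commutes with $\partial_\theta$, so
\begin{equation}\label{zv}
\sup_t\|\partial_\theta(z-\delta v)(t)\|_{L^2(\R\times\T)}\le C\delta^2+o(1).
\end{equation}

Equation \eqref{profile} implies that $\bar\eta''(\E(V),\bar\Pi Y)=\Or(h)$ for
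all $Y\in E$, that is, $\bar\Pi\E(V)=\Or(h)$. The function $\E(V)$ has mean
value zero in $\theta$, and $\bar A-\bar\lambda$ has a uniformly bounded inverse
on the kernel of $\bar\Pi$. So we can find $W=\Or(1)$, with mean value zero and
with values in this kernel, such that
$$
\varphi_x(\bar A-\bar\lambda)\partial_\theta W=-(1-\bar\Pi)\E(V).
$$
Now \eqref{resid} is $\Or(h^2)$. With $D=h\partial_x$ and
$r=\partial_tu^a+\partial_xf(u^a)$ we have obtained
\begin{equation}\label{approx}
\|D^kr(t)\|_{L^2}\le Ch^2,\qquad|D^k\partial_xu^a|\le C,\qquad k=0,1,2 .
\end{equation}

\smallskip
Next let $u$ be the smooth solution with $u(0)=u^a(0)$. The difference $y=u-u^a$
satisfies
\begin{equation}\label{err}
\partial_ty+A(u)\partial_xy=-\big(A(u)-A(u^a)\big)\partial_xu^a-r .
\end{equation}
Put $n(t)=\sum_{k\le2}\|D^ky(t)\|_{L^2}$, and consider an initial time interval
on which $n\le h^{3/2}$. By Sobolev's inequality
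$|y|+|Dy|\le Ch^{-1/2}n\le Ch$ there. So $u$ is small, and $\partial_xy$,
$\partial_xu$, $\partial_tu$ are bounded uniformly in $h$. Writing
$A_x=\partial_x(A(u))$, we have
$$
[D,A(u)]\partial_xy=A_xDy,\qquad
[D^2,A(u)]\partial_xy=2A_xD^2y+(DA_x)Dy .
$$
Here $|A_x|\le C$ and $|DA_x|\le C(1+h^{-1}|D^2y|)$. Since $|Dy|\le Ch$, both
commutators have $L^2$ norm at most $Cn$. By \eqref{approx} and Leibniz' rule
the same is true of $D^k\big((A(u)-A(u^a))\partial_xu^a\big)$ for $k\le2$.
We apply $D^k$ to \eqref{err}, multiply by $\eta''(u)D^ky$ and integrate by
parts. This gives
$$
\frac d{dt}\sum_{k\le2}\int\eta''(u)(D^ky,D^ky)\,dx\le Cn(n+h^2),
$$
and $n\le Ch^2$ by Gronwall's lemma. For small $h$ this improves the assumption
$n\le h^{3/2}$. It follows that $u$ exists on all of $[0,T]$ and that
$n\le Ch^2$ there.

\smallskip
The support of $y$ lies in a fixed compact set, so
$\|\partial_xy(t)\|_{L^1}\le Ch$. Since $\TV\bar u(t)\to0$, we get from
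\eqref{ansatz}
$$
\TV u(t)=\int|\partial_\theta z(t,x,\varphi/h)|\,\varphi_x\,dx+o(1)
=\frac1L\iint|\partial_\theta z|\,d\theta\,dx+o(1),
$$
uniformly in $t$. In the last step we took $\varphi$ as the variable of
integration and used that $|\partial_\theta z|$ is uniformly Lipschitz. The
proposition now follows from \eqref{zv}.
\end{proof}

\begin{prop}\label{crit}
Assume that for every $\Lambda>1$ there are $T>0$, a background on $[0,T]$ with
splitting $B$, and a smooth solution $v(t,\theta)$ of
$\partial_tv+B(t,0)\partial_\theta v=0$, periodic in $\theta$, such that
\begin{equation}\label{ampl}
\|\partial_\theta v(t)\|_{L^1}>\Lambda\|\partial_\theta v(0)\|_{L^1},
\qquad T/\Lambda\le t\le T .
\end{equation}
Then the state $0$ is unstable.
\end{prop}

\begin{proof}
Given $\eps$, take $\Lambda=2/\eps^2$. We may subtract the mean value from $v$.
Solve \eqref{lim} for every $x$ with the data $v(0,\cdot)$. By continuity,
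\eqref{ampl} remains true for $x$ near $0$. Multiply this solution by a non-zero
cutoff function of $x$ supported there, and apply Proposition~\ref{wkb}, first
choosing $\delta$ and then $h$ small. After a dilation we get a smooth compactly
supported solution on $[0,1]\times\R$ with $|u|\le\eps$ and
$$
0<\TV u(0)\le\eps,\qquad\TV u(t)\ge\Lambda\,\TV u(0)\quad\text{for }
1/\Lambda\le t\le1 .
$$
Now add translates of $u$ with disjoint supports, so many that the total initial
variation lies in $[\eps/2,\eps]$. The sum satisfies \eqref{infl}.
\end{proof}

\section{The commutator condition}\label{first}

\begin{thm}\label{main}
Assume \eqref{sym}. Let $\lambda_0$ be an eigenvalue of $A(u_*)$, and define
$M(r)$ by \eqref{Mr}. If $[M(r_0),M(r_1)]\ne0$ for some $r_0\in\R^d$ and some
eigenvector $r_1$ of $A(u_*)$ with eigenvalue different from $\lambda_0$, then
$u_*$ is unstable. In particular the conclusions of Theorem~\ref{nonex} hold.
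\end{thm}

\begin{proof}
We use the normalizations of Section~\ref{short}, so that $A(0)r_1=\mu r_1$ with
$\mu\ne0$. Differentiating $N=\Pi(A-\lambda)\Pi$ at $0$, we see that $N'(0)r$
differs from $M(r)$ on $E$ by a multiple of the identity. Hence the symmetric
operators
$$
B'=N'(0)r_0,\qquad B''=N'(0)(r_0+r_1)
$$
do not commute. Given $\Lambda>1$, apply Lemma~\ref{RS} with $m\Lambda$ in place
of $\Lambda$, and put $t_0=\sum\tau_j$, $T=\Lambda t_0$. Divide $[0,t_0]$ into
consecutive intervals of lengths $\tau_j$, and let $\chi$ be the characteristic
function of the union of those with $j$ even. The solution operator of
\begin{equation}\label{chi}
\partial_tv+\big(B'+\chi(t)(B''-B')\big)\partial_\theta v=0
\end{equation}
at a time $t\ge t_0$ is $e^{-(t-t_0)B'\partial_\theta}\U$. The inverse of the
first factor has norm at most $m$ on $L^1$. So \eqref{ampl} holds for the
solution whose initial value is given by the lemma.

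By Duhamel's formula, this solution depends continuously on $\chi\in L^1(0,T)$
as an element of $C([0,T];H^1(\T))$. We can therefore replace $\chi$ by a
function in $C_0^\infty(]0,T[)$ and keep \eqref{ampl}.

Let $w$ solve $\partial_tw+A(0)\partial_xw=0$ with
$$
w(0,x)=\zeta(x)r_0+\chi(-x/\mu)r_1,
$$
where $\zeta\in C_0^\infty(\R)$ equals $1$ for $|x|\le\|A(0)\|T$. Then
$w(t,0)=r_0+\chi(t)r_1$ on $[0,T]$. The solutions $\bar u_h$ of \eqref{cl} with
data $hw(0)$ satisfy $\bar u_h/h\to w$, so they form a background with splitting
$B=N'(0)w$. At $x=0$ equation \eqref{lim} is \eqref{chi}, and
Proposition~\ref{crit} applies.
\end{proof}

\begin{remark}
Suppose that $m=2$. Modulo the identity, the symmetric operators on $E$ form a
plane, and two of them commute only if they are linearly dependent in this
plane. So the theorem applies whenever $r\mapsto M(r)$ maps onto the plane (the
two eigenvalues cross conically) and $M(r_1)$ is not scalar for some eigenvector
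$r_1$ of another family. For $d\ge3$ these are generic conditions at a double
eigenvalue.
\end{remark}

\begin{ex}
The system
\begin{align*}
\partial_tu_1+\partial_x(u_1^2/2+u_2u_3)&=0,\\
\partial_tu_2+\partial_x(u_2^2/2+u_1u_3)&=0,\\
\partial_tu_3+\partial_x(u_3+u_1u_2)&=0
\end{align*}
has a symmetric Jacobian, so $|u|^2$ is an entropy. At the origin $E$ is spanned
by $e_1,e_2$, and
$$
M(e_1)=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
M(e_3)=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$
Hence the origin is unstable.
\end{ex}

\section{Splitting of higher order}\label{higher}

We keep the notation of Section~\ref{short}. By a wave curve of speed $\mu_0$ we
mean a smooth curve $\gamma(s)$, defined near $s=0$, such that
$$
\gamma(0)=0,\qquad A(\gamma(s))\dot\gamma(s)=\mu(s)\dot\gamma(s),
$$
where $\mu$ is smooth and $\mu(0)=\mu_0$. If $\sigma$ is a small smooth solution
of $\partial_t\sigma+\mu(\sigma)\partial_x\sigma=0$, then $\gamma(\sigma)$
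solves \eqref{cl}.

\begin{thm}\label{main2}
Let $\gamma_1,\gamma_2$ be wave curves of the same speed $\mu_0\ne0$. Assume that
$$
N(\gamma_i(s))=s^{k_i}B_i+\Or(s^{k_i+1}),\qquad i=1,2,
$$
with positive integers $k_i$ and $[B_1,B_2]\ne0$. Then $0$ is unstable.
\end{thm}

\begin{proof}
Extend the notation $\gamma_j,k_j,B_j$ with period $2$ in $j$, and let
$\mu_j(s)$ be the speed along $\gamma_j$. Given $\Lambda>1$, take $J$ and
$\tau_j$ from Lemma~\ref{RS} and put $T=\Lambda J$. Choose
$\psi_j\in C_0^\infty(]j-1,j[)$ with $\int\psi_j^{k_j}=\tau_j$, and solve
$$
\partial_t\sigma_j+\mu_j(\sigma_j)\partial_x\sigma_j=0,\qquad
\sigma_j(0,x)=h^{1/k_j}\psi_j(-x/\mu_0).
$$
For small $h$ the solution is smooth on $[0,T]$, and $h^{-1/k_j}\sigma_j$ tends
to $\psi_j(t-x/\mu_0)$ in $C^\infty$. The support of each $\sigma_j$ moves
exactly with the speed $\mu_0$, so the supports remain disjoint. Consequently
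$\bar u_h=\sum_1^J\gamma_j(\sigma_j)$ is a background, and its splitting is
$$
B(t,x)=\sum_{j=1}^J\psi_j(t-x/\mu_0)^{k_j}B_j .
$$
For $x=0$ and $t\ge J$ the solution operator of \eqref{lim} is $\U$. The theorem
follows from Proposition~\ref{crit}.
\end{proof}

Now let $\R^d=\R^{d_0}\times(\R^2)^\nu$ with $\nu\ge2$. Let $O(2)$ act trivially
on the first factor and in the usual way on each of the others, and assume that
$f$ commutes with this action. Write $\R^d=\R^d_+\oplus\R^d_-$ for the
decomposition into eigenspaces of the reflection in the first coordinate axis of
$\R^2$. The elements of $\R^d_+$ are the plane polarized states. For such a
state $A(u)$ commutes with the reflection, so $A(u)=A_+(u)\oplus A_-(u)$.

Let $u_*\in\R^{d_0}\times\{0\}$. Then $A(u_*)=A_0\oplus(A_1\otimes I_2)$, where
$A_1$ is a $\nu\times\nu$ matrix. We assume that $A_+(u_*)=A_0\oplus A_1$ has
simple eigenvalues. Each eigenvalue $\lambda_i$ of $A_1$ is then a double
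eigenvalue of $A(u_*)$. For $u\in\R^d_+$ near $u_*$ it continues to simple
eigenvalues $\lambda_i^\pm(u)$ of $A_\pm(u)$.

\begin{prop}\label{rot}
Let $\lambda_1\ne\lambda_2$ be eigenvalues of $A_1$, and let $\gamma$ be the
integral curve in $\R^d_+$ of a non-vanishing eigenvector field for
$\lambda_2^+$, with $\gamma(0)=u_*$. If $(\lambda_1^+-\lambda_1^-)(\gamma(s))$
does not vanish to infinite order at $s=0$, then $u_*$ is unstable.
\end{prop}

\begin{proof}
We may assume that $u_*=0$ and $\lambda_1=0$. The eigenspace $E$ is a copy of
$\R^2$ with the usual action of $O(2)$. Let
$(\lambda_1^+-\lambda_1^-)(\gamma(s))=2cs^k+\Or(s^{k+1})$ with $c\ne0$. On
$\R^d_+$ we have $N=\frac12(\lambda_1^+-\lambda_1^-)(\Pi^+-\Pi^-)$, where
$\Pi^\pm$ are the eigenprojections of $A_\pm$. If $R$ is the rotation by
$\pi/4$, then $R\gamma$ is a wave curve of the same speed as $\gamma$, and
$N(Ru)=RN(u)R^{-1}$. Theorem~\ref{main2} applies to $\gamma$ and $R\gamma$, with
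$$
B_1=c\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
B_2=RB_1R^{-1}=c\begin{pmatrix}0&1\\1&0\end{pmatrix}.\qedhere
$$
\end{proof}

\begin{remark}
The model $\partial_tu+\partial_x(|u|^2u)=0$ in $\R^2$ has $\nu=1$. It contains
no second family of transverse waves to play the role of the background, which
explains why the instability is not seen there.
\end{remark}

\section{Some physical examples}\label{examples}

We first note that instability requires a change of multiplicity. This is the
usual interaction estimate for smooth solutions, cf.\ \cite{Gl, Sch}.

\begin{lma}\label{const}
Suppose that the eigenvalues of $A(u)$ have constant multiplicities near $u_*$.
Then \eqref{glimm} holds for smooth solutions that are close to $u_*$, are equal
to $u_*$ for large $|x|$, and have small initial variation. In particular $u_*$
is not unstable.
\end{lma}

\begin{proof}
Let $\lambda_1(u)<\lambda_2(u)<\cdots$ be the eigenvalues and $\Pi_i(u)$ the
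spectral projections, which are smooth. For $p_i=\Pi_i(u)\partial_xu$ we have
$\partial_tu=-\sum\lambda_jp_j$, and hence
$$
\partial_tp_i+\partial_x(\lambda_ip_i)
=\sum_{j,k}(\lambda_k-\lambda_j)\big(\Pi_i'(u)p_j\big)p_k .
$$
The terms with $j=k$ vanish. Put
$$
S=\sum_i\int|p_i|\,dx,\quad I=\sum_{j>k}\int|p_j||p_k|\,dx,\quad
Q=\sum_{j>k}\iint_{x<y}|p_j(x)||p_k(y)|\,dx\,dy .
$$
Then $\dot S\le CI$ and $\dot Q\le-cI+CSI$ with $c>0$. So for a suitable $C_1$
the function $S+C_1Q$ decreases as long as $S$ is small. Since $Q\le S^2$, this
gives $S(t)\le2S(0)$ when $S(0)$ is small.
\end{proof}

\subsection{Elasticity}
Plane waves in a hyperelastic solid of unit density satisfy
\begin{equation}\label{elast}
\partial_tp-\partial_xv=0,\qquad\partial_tv-\partial_xW'(p)=0,\qquad p,v\in\R^3 .
\end{equation}
Here $p$ and $v$ are the derivatives of the displacement with respect to $x$ and
$t$, and $W(p)$ is the stored energy of the deformation gradient
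$I+p\otimes e_1$. For an isotropic material, $W$ is invariant under the action
of $O(2)$ on $p_\perp=(p_2,p_3)$, and
$$
W''(0)={\rm diag}\,(\kappa,\mu,\mu),
$$
where $\mu$ is the shear modulus and $\kappa$ the longitudinal modulus. We make
the usual assumption $\kappa>\mu>0$. Then $\eta=|v|^2/2+W(p)$ satisfies
\eqref{sym} near the undeformed state $p=v=0$. The characteristic speeds are
$\pm c$, where $c^2$ runs through the eigenvalues of $W''(p)$. The two values of
$c$ near $\sqrt\mu$ are the shear speeds.

\begin{thm}\label{elthm}
Let $W$ be real analytic. The undeformed state is unstable for \eqref{elast} if
and only if the two shear speeds are not identically equal near $p=0$.
\end{thm}

\begin{proof}
If they are identically equal, Lemma~\ref{const} applies. Assume that they are
not. Near any state $((p_1,0,0),0)$ with $p_1$ small we are in the situation of
Proposition~\ref{rot}, with $d_0=\nu=2$. For $p=(p_1,p_2,0)$, let $c_+(p)$ and
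$c_-(p)$ be the shear speeds with polarization in the plane $p_3=0$ and normal
to it. They are analytic, and $c_+-c_-$ is not identically zero, by rotational
symmetry. We take $\lambda_1^\pm=c_\pm$ and $\lambda_2^\pm=-c_\pm$.

The curves $\gamma$ in Proposition~\ref{rot} project to the integral curves of
an analytic eigenvector field of $W''(p)$ in the plane $p_3=0$, which equals
$e_2$ on the $p_1$-axis. The curves that start on any interval of this axis
around $0$ fill a neighborhood of $0$ in the plane. So there are starting points
arbitrarily close to $0$ for which $c_+-c_-$ does not vanish identically along
the curve. By analyticity it vanishes to finite order at the starting point, so
the corresponding states are unstable. It remains to apply Lemma~\ref{closed}.
\end{proof}

\begin{ex}
For most materials analyticity is not needed. Let $W=F(p_1,|p_\perp|^2/2)$ with
$F$ smooth. At $p=(p_1,p_2,0)$ we have $c_-^2=F_2$, and $c_+^2$ is the smaller
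eigenvalue of
$$
\begin{pmatrix}F_{11}&F_{12}\,p_2\\F_{12}\,p_2&F_2+F_{22}\,p_2^2\end{pmatrix}.
$$
Thus
$$
c_+^2-c_-^2=\Big(F_{22}-\frac{F_{12}^2}{F_{11}-F_2}\Big)p_2^2+\Or(p_2^4).
$$
By Proposition~\ref{rot}, the undeformed state is unstable as soon as
$(\kappa-\mu)F_{22}(0)\ne F_{12}(0)^2$. For the St.\ Venant--Kirchhoff material,
$$
F(p_1,r)=\frac\kappa2\Big(p_1+\frac{p_1^2}2+r\Big)^2+\mu r,
$$
we have $F_{12}(0)=F_{22}(0)=\kappa$, and the condition holds for all
$\kappa>\mu>0$.
\end{ex}

\subsection{Magnetohydrodynamics}
Consider plane waves in a perfectly conducting polytropic gas, with constant
longitudinal magnetic field $H_1\ne0$. The seven conserved quantities are the
density $\rho$, the momentum $\rho v$, the transverse field $H_\perp$ and the
total energy. The negative of the physical entropy density satisfies
\eqref{sym}, and the system has the symmetry of Section~\ref{higher} with
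$d_0=3$, $\nu=2$.

\begin{prop}
Every state with positive density and pressure and with $v_\perp=H_\perp=0$ is
unstable.
\end{prop}

\begin{proof}
Let $c$ be the sound speed and $c_A=|H_1|/\sqrt\rho$ the Alfv\'en speed. At a
plane polarized state the eigenvalues of $A_-$ are $v_1\pm c_A$. Those of $A_+$
are $v_1$ and $v_1\pm c_*$, where
$$
(c_*^2-c^2)(c_*^2-c_A^2)=c_*^2H_2^2/\rho .
$$
Suppose that $c\ne c_A$ at the given state. Then $A_+$ has simple eigenvalues
there, and the root $c_*$ close to $c_A$ differs from $c_A$ by $H_2^2$ times a
non-vanishing factor. The eigenvector of $A_+$ for the eigenvalue $v_1-c_A$ has
a non-zero $H_2$-component. So Proposition~\ref{rot} applies, with
$\lambda_1=v_1+c_A$, $\lambda_2=v_1-c_A$ and a zero of order two. The states with
$c=c_A$ are covered by Lemma~\ref{closed}.
\end{proof}

\section{Data without bounded solutions}\label{unbounded}

The solutions constructed so far have small amplitude. We do not know whether
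\eqref{elast} has a bounded entropy solution for all data of small variation.
We shall see, however, that this cannot follow from \eqref{sym} alone.

Let $u\in\R^2$, and let $w$ be a real symmetric $2\times2$ matrix with trace zero
and $\|w\|<1$. Consider the four equations
\begin{equation}\label{model}
\partial_tw=0,\qquad\partial_tu+\partial_xy=0,\qquad\text{where }y=(1+w)^{-1}u .
\end{equation}
The function $\eta=\frac12\langle y,u\rangle+\frac12\tr w^2$ is an entropy, with
flux $|y|^2/2$. Its second derivative in the direction $(\dot w,\dot u)$ is
$$
\big\langle(1+w)^{-1}(\dot u-\dot wy),\dot u-\dot wy\big\rangle+\tr\dot w^2,
$$
so \eqref{sym} holds.

\begin{thm}\label{linf}
For every $\eps>0$ there are compactly supported data $(w_0,u_0)$ of total
variation at most $\eps$ for which \eqref{model} has no bounded weak solution on
$[0,T[\,\times\R$, for any $T>0$.
\end{thm}

We need a factorization which is well known in the design of birefringent and
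digital filters \cite{HAC, VH}.

\begin{lma}\label{factor}
Let $a(z)=\sum_0^na_kz^k$ with $a_k\in\R^2$, and suppose that $|a(z)|=1$ for
$|z|=1$. Then there are a unit vector $e\in\R^2$ and orthogonal projections $P_j$
of rank one in $\R^2$ such that
$$
a(z)=(1-P_n+zP_n)\cdots(1-P_1+zP_1)e .
$$
\end{lma}

\begin{proof}
For $n\ge1$ the coefficient of $z^n$ in $|a(z)|^2$ is $\langle a_n,a_0\rangle$,
which must vanish. So we can choose $P_n$ with $P_na_0=0$ and $P_na_n=a_n$. Then
$(1-P_n+z^{-1}P_n)a(z)$ satisfies the assumptions with $n-1$ in place of $n$,
and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{linf}]
Let $n=2m$, and consider Fej\'er's polynomial
$$
F(z)=\frac14\sum_{j=1}^m\frac{z^{m-j}-z^{m+j}}j .
$$
Since $|\sum_1^mj^{-1}\sin j\theta|<2$, we have $|F|<1$ on the unit circle. By
the Fej\'er--Riesz theorem there is a real polynomial $G$ of degree at most $n$
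with $|F|^2+|G|^2=1$ there. We apply Lemma~\ref{factor} to $a=(F,G)$. Notice that
\begin{equation}\label{log}
|a_0+\dots+a_m|\ge\tfrac14\log m .
\end{equation}

For $0<\alpha<1/(2n)$ and $\beta>0$ we take $w_0=\alpha(2P_j-1)$ on $]j-1,j[$,
$1\le j\le n$, and $u_0=\beta e$ on $]-1,0[$. Both vanish elsewhere. The total
variation is at most $C(n\alpha+\beta)$.

A bounded weak solution has $w=w_0$ and $(1+w_0)\partial_ty+\partial_xy=0$. In
particular $y$ is weakly continuous in $x$ with values in the distributions in
$t$. In the $j$th layer, $P_jy$ and $(1-P_j)y$ solve scalar transport equations,
and they cross the layer from left to right in the times $1+\alpha$ and
$1-\alpha$. Outside the layers $y$ moves with speed $1$. All speeds lie in
$]0,2]$, so $y(t,x)$ is determined by the data on $[x-2t,x]$. For $x>n$ we
obtain
$$
u(t,x)=\beta\sum_{k=0}^na_k\,1_{]0,1[}\big(t-x+2\alpha(m-k)\big).
$$
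If $0<t-x<2\alpha$, the right hand side is $\beta(a_0+\dots+a_m)$. By
\eqref{log}, $|u|\ge\frac14\beta\log m$ on a set of positive measure in
$n<x<t<n+1$. This conclusion only uses the data on $[-n-2,n+2]$.

For each integer $l\ge1$ we choose first $\beta$ small, then $m$ large, and then
$\alpha$ small, so that the variation is at most $2^{-l}\eps$ and
$\frac14\beta\log m\ge l$. We move these data by the increasing affine map that
takes $[-n-2,n+2]$ onto $[2^{-l-1},2^{-l}]$, and sum over $l$. The sum has total
variation at most $\eps$. A bounded weak solution with these data on $[0,T[$
would satisfy $|u|\ge l$ on a set of positive measure whenever $2^{-l}<T$, which
is impossible.
\end{proof}

\end{document}
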